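\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newenvironment{proof1}{\medskip\par\noindent{\bf Proof.}}{\hfill $\Box$\medskip\par}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\la{\lambda}
\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Reachable states of the Korteweg--de Vries equation and of evolution equations of arbitrary order via ramified Laplace and Borel transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\begin{center}{\bf Abstract}\end{center}

We determine the states that a linear evolution equation with constant coefficients, of any order $m\ge2$, can reach on an interval with square integrable Dirichlet controls. They are the functions in a weighted Bergman space on an explicit polygon which satisfy the compatibility conditions at the uncontrolled end. For the Korteweg--de Vries equation controlled from the left the polygon is a regular hexagon, and we also describe exactly the small reachable states of the nonlinear equation. This extends the theorem of A.~Hartmann and M.-A.~Orsoni on the heat equation, and replaces a sufficient condition of P.~Martin, I.~Rivas, L.~Rosier and P.~Rouchon by a characterization. The proofs transport half-plane results by Laplace and Borel transforms of order~$m$.

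}

\bigskip

\section{Introduction}

The question of which states a boundary control can produce, when the equation smooths whatever enters through the boundary, goes back to the work of H.~O.~Fattorini and D.~L.~Russell~\cite{FR} in 1971. Such states are analytic inside the space interval, so an answer has to name both a complex domain and a norm. The question is also one of surjectivity for a Borel map. For an equation of order $m$ in space, the traces of the solution at the uncontrolled end are Gevrey functions of order $m$ in time, and their derivatives at the final time determine the final state. The difficulty is that the control space fixes the type of these Gevrey functions, while the usual forms of Borel's theorem lose a constant factor in the type.

The closest earlier results, stated on the interval $(0,1)$, are these:
\begin{itemize}
\item[(i)] For the heat equation with $L^2$ Dirichlet controls at both ends, A.~Hartmann and M.-A.~Orsoni~\cite{HO} proved that the reachable space is the Bergman space of the square with diagonal $(0,1)$. This completed a series of works~\cite{MRR,DE,HKT,Or,KNT}. Later developments for second order equations include~\cite{ELT,Gl}.
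\item[(ii)] The linear Korteweg--de Vries (KdV) equation with left Dirichlet control,
\begin{equation}\label{eq.kdv}
y_t+y_{xxx}+ay_x=0,\qquad y(t,0)=u(t),\qquad y(t,1)=y_x(t,1)=0,
\end{equation}
is null controllable~\cite{Ro04,GG}. For $a\ge0$, P.~Martin, I.~Rivas, L.~Rosier and P.~Rouchon~\cite{MRRR} showed that a state is reachable if it satisfies the compatibility conditions at $1$ and is holomorphic in a disc centred at $1$ of radius greater than $e^{1/(3e)}(1+a)^{1/3}$.
\item[(iii)] C.~Laurent, I.~Rivas and L.~Rosier~\cite{LRR} treated nonlinear equations of any order, among them KdV and Kuramoto--Sivashinsky. They reach the small compatible states that are holomorphic in a sufficiently large domain.
\end{itemize}
The conditions in (ii) and (iii) are only sufficient. As far as we know, the reachable space had not been identified for~\eqref{eq.kdv}, nor for a parabolic equation of higher order with Dirichlet conditions.

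We solve this problem for every order and arbitrary constant lower order terms (Theorems~\ref{th.main} and~\ref{th.two}). For~\eqref{eq.kdv} the answer is the following. Let $\Pi$ be the open regular hexagon with centre $1$ and a vertex at $0$, and put $P=-\partial_x^3-a\partial_x$. In any positive time, the states reached from rest with $L^2$ controls are exactly the holomorphic functions $f$ on $\Pi$ such that
$$
\int_\Pi|f(z)|^2\operatorname{dist}(z,\partial\Pi)\,dA(z)<\infty,\qquad (P^nf)(1)=(P^nf)'(1)=0\quad(n\ge0).
$$
For order $m\ge4$ several Dirichlet data are available at the controlled end. We show that the value $y(t,0)$ alone reaches the same states as all of them together, up to finitely many linear conditions, which disappear precisely when Fattorini's test is satisfied. Finally, the same hexagon describes the small reachable states of the nonlinear KdV equation (Theorem~\ref{th.nonlinear}).

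The plan of the proof is taken from J.~Jim\'enez-Garrido, J.~Sanz and G.~Schindl~\cite{JSS}. They studied the surjectivity of the Borel map in sectors by starting from a complete answer in a half-plane, and transporting it with Laplace and Borel transforms of arbitrary order. Our half-plane statements are the Paley--Wiener theorem and the splitting of $L^2$ into two Hardy spaces. We transport the first with the Laplace kernel of order $m$, and the second with the Borel kernel of order $m$, a Mittag-Leffler function. In~\cite{JSS} each transform gives up some opening and a constant factor in the type. Here nothing can be given up, so Section~\ref{sect.transforms} proves Hilbert space versions without loss.

Variable coefficients, other boundary conditions and large states of the nonlinear equation are not treated here.

\section{Preliminaries}

\subsection{Notation}

We write $\N_0=\{0,1,\dots\}$ and $\C_\pm=\{\pm\Re\la>0\}$, and $H^2(\C_\pm)$ are the Hardy spaces. Powers are principal unless otherwise stated, and $\widehat u(\tau)=\int u(t)e^{-i\tau t}dt$. The letter $C$ denotes constants that may change, and $\asymp$ means comparability. Throughout,
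$$m\ge2,\qquad k=\lfloor m/2\rfloor,\qquad q=m-k.$$

A bounded operator $B$ between Hilbert spaces is \emph{almost onto} if its range has finite codimension, in which case the range is closed. This property is stable under compact perturbations. It holds if and only if the transpose satisfies $\|\ell\|\le C\|B'\ell\|+\|Q\ell\|$ for some compact operator $Q$.

\subsection{Polygons and weighted Bergman spaces}

Let $\Theta$ be the set of the $2m$ odd multiples of $\pi/(2m)$ in $(-\pi,\pi)$. For $1\le l\le m$, $\tau\in\R$ and $\mu\in\C$ we put
$$
\alpha_l=\frac{\pi(2l-k-1)}{m},\qquad \omega_l=e^{i\alpha_l},\qquad \nu_l(\tau)=\omega_l(i\tau)^{1/m},\qquad e_\mu(z)=e^{\mu(1-z)}.
$$
The argument of $\nu_l(\tau)$ is $\alpha_l\pm\pi/(2m)$, according to the sign of $\tau$. Modulo $2\pi$, these arguments run once through $\Theta$. Those with $l\le k$ are the $\theta\in\Theta$ such that
$$|\theta|\le\theta_0:=\frac{(2k-1)\pi}{2m}<\frac\pi2.$$

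A bounded open convex polygon $\Omega$ is \emph{admissible} if each side lies on a line $\Re(e^{i\theta}z)=\text{const}$ with $\theta\in\Theta$. We set
$$\delta(z)=\operatorname{dist}(z,\partial\Omega),\qquad h(\mu)=\sup_{z\in\Omega}\Re\big(\mu(1-z)\big),\qquad h_l(\tau)=h(\nu_l(\tau)).$$
We denote by $\A(\Omega)$ the Hilbert space of holomorphic functions on $\Omega$ with
$$\|f\|^2=\int_\Omega|f|^2\,\delta^{m-2}\,dA<\infty.$$
The mean value inequality gives $|f(z)|\le C\|f\|\delta(z)^{-m/2}$.

The polygon of main interest is
$$
\Pi=\big\{z:\ \Re\big(e^{i\theta}(1-z)\big)<\rho\ \text{ for all }\theta\in\Theta\text{ with }|\theta|\ge\theta_0\big\},\qquad\rho:=\cos\theta_0.
$$
Its closure is the convex hull of $0$ and a regular $2m$-gon with centre $1$ and inradius $\rho$. It is a square for $m=2$, a regular hexagon for $m=3$, and it has $2q+2$ sides in general. Since $\Pi$ contains the disc $|z-1|<\rho$, has $0$ as a vertex and lies in the sector $\Re(e^{\pm i\theta_0}z)>0$, for $\Omega=\Pi$ we have
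\begin{equation}\label{eq.h}
h_l(\tau)=\Re\nu_l(\tau)\ge\rho|\tau|^{1/m}\quad(l\le k),\qquad h_l(\tau)=\rho|\tau|^{1/m}\quad(l>k).
\end{equation}
For $\tau\neq0$, the inequality is an equality exactly when $\arg\nu_l(\tau)=\pm\theta_0$.

\begin{lemma}\label{lem.ode}
Let $Q$ be a polynomial of degree $m$, and let $g$ be holomorphic on $\Pi$ with $f:=Q(\partial)g\in\A(\Pi)$. Then $g,\dots,g^{(q-1)}$ extend continuously to $\overline\Pi$, and are bounded by $C\big(\|f\|+\sum_{j<m}|g^{(j)}(1)|\big)$.
\end{lemma}
\begin{proof1}
After subtracting a solution of the homogeneous equation, $g(z)=\int_1^zE(z-\zeta)f(\zeta)d\zeta$, where $E$ is entire with a zero of order $m-1$ at $0$. For $\zeta=1+t(z-1)$, convexity gives $\delta(\zeta)\ge\rho(1-t)$. So the integrand for $g^{(j)}$ is at most $C\|f\|(1-t)^{m/2-1-j}$, which is integrable when $j<q$. Dominated convergence gives the continuity.
\end{proof1}

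\subsection{The control system, its characteristic roots and the input map}\label{sub.system}

Let $P$ be a complex polynomial with leading term $(-1)^{q+1}\xi^m$. We also write $P$ for $P(\partial_x)$, and we put $\beta g=(g(0),\dots,g^{(k-1)}(0))$. Given $T>0$ and a linear subspace $U$ of $\C^k$, we consider on $(0,T)\times(0,1)$ the system
\begin{equation}\label{eq.system}
\partial_ty=Py,\qquad \beta y(t,\cdot)=u(t)\in U,\qquad \partial_x^jy(t,1)=0\quad(0\le j<q),\qquad y(0,\cdot)=0.
\end{equation}
For $m=2,3,4,5$ this covers the heat equation and the linear KdV, Kuramoto--Sivashinsky and Kawahara equations. \emph{We always assume that $U$ contains a vector $u_*$ whose first coordinate is $1$}, that is, the value $y(t,0)$ is actually controlled.

Smooth solutions are unique by the usual energy estimate; for odd $m$ one first substitutes $y=e^{cx}\widetilde y$, with $c$ such that $\Re P(c+i\xi)$ is bounded above on $\R$. We will see that they exist for $u\in C_c^\infty(0,T;U)$, and that $u\mapsto y(T,\cdot)$ extends continuously from $L^2(0,T;U)$ into $C^\infty(0,1)$. The range of this extension is the \emph{reachable space} $\mathcal R_T(U)$. Identifying holomorphic functions with their restrictions to $(0,1)$, we will compare it with the closed subspace
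$$
X=\{f\in\A(\Pi):\ (P^nf)^{(j)}(1)=0\ \text{ for all } n\in\N_0,\ 0\le j<q\}.
$$
Note that a holomorphic germ $f$ at $1$ is determined by the numbers $(P^nf)^{(j)}(1)$, $n\in\N_0$, $0\le j<m$.

Let $\mathcal S_\la$ be the space of solutions of $Pg=\la g$ that vanish to order at least $q$ at $1$. It has the basis $\psi_q(\la),\dots,\psi_{m-1}(\la)$ defined by $\psi_j(\la)^{(n)}(1)=\delta_{nj}$, $0\le n<m$. These functions are entire in $(\la,z)$. They and their $z$-derivatives are $O(\exp(C|\la|^{1/m}))$ for bounded $z$.

The substitution $y=e^{cx+\la_0t}\widetilde y$ replaces $P(\xi)$ by $P(\xi+c)-\la_0$. It multiplies $X$ and the reachable space by $e^{-cx}$, and it acts on $U$ and on the spaces $\beta\mathcal S_\la$ by one invertible matrix which preserves the first coordinate. Our statements on~\eqref{eq.system} are invariant under it, and we use it for two normalizations.

First we choose $c$ so that $P$ has no term of degree $m-1$. For large $|\la|$ the roots of $P(-\mu)=\la$ are then simple, and have the form
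\begin{equation}\label{eq.roots}
\mu_l(\la)=\omega_l\la^{1/m}+o(1),\qquad 1\le l\le m.
\end{equation}
On $\overline{\C_+}$ we have $\Re\mu_l\ge\rho|\la|^{1/m}-C$ for $l\le k$. For $l>k$ we have $\Re\mu_l\le C$, since $\theta_0+\pi/m\ge\pi/2$. By Lagrange interpolation, a second basis of $\mathcal S_\la$ is
\begin{equation}\label{eq.phi}
\varphi_l(\la)=e^{-\mu_l}\Big(e_{\mu_l}-\sum_{n>k}\kappa_{nl}(\la)e_{\mu_n}\Big),\qquad
\kappa_{nl}(\la)=\prod_{p>k,\ p\ne n}\frac{\mu_l-\mu_p}{\mu_n-\mu_p},\qquad l\le k.
\end{equation}
As $\la\to\infty$ in $\overline{\C_+}$, the $\kappa_{nl}(\la)$ have finite limits $\kappa_{nl}$, and $(-\la^{1/m})^{-j}\varphi_l(\la)^{(j)}(0)\to\omega_l^j$. The limit is a Vandermonde matrix. So for large $\la\in\overline{\C_+}$ the map $\beta\colon\mathcal S_\la\to\C^k$ has an inverse $K(\la)$, and for $u=(u_0,\dots,u_{k-1})$,
\begin{equation}\label{eq.K}
K(\la)u=\sum_{l\le k}a_l(\la,u)\varphi_l(\la),\qquad a_l(\la,u)\to u_0a_l,\qquad\text{where}\quad \sum_{l\le k}a_l\omega_l^j=\delta_{j0}\quad(0\le j<k).
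\end{equation}

Secondly, we take $\la_0>0$ so large that the roots are distinct, and $\mu_l$, $\varphi_l$, $K$ are holomorphic, in a neighbourhood of all of $\overline{\C_+}$. The asymptotic relations above are unaffected.

For $u\in C_c^\infty(\R;\C^k)$, the function $y(t,\cdot)=\frac1{2\pi}\int e^{i\tau t}K(i\tau)\widehat u(\tau)d\tau$ is a smooth solution of the equation and the boundary conditions. On $[0,1]$, $K(\la)$ and its $x$-derivatives grow at most polynomially for $\la\in\overline{\C_+}$. Moving the line of integration to the right, we see that $y$ vanishes before the support of $u$. We shift the time interval to $(-T,0)$, so that the final state is given by the \emph{input map}
\begin{equation}\label{eq.input}
\Phi u=\frac1{2\pi}\int_\R K(i\tau)\widehat u(\tau)\,d\tau,\qquad\text{and}\qquad \Phi u=0\ \text{ if }\operatorname{supp}u\subset[0,\infty).
\end{equation}

\section{Laplace and Borel transforms without loss}\label{sect.transforms}

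Up to power factors and the change of variable $z=w^{-m}$, the Laplace transform of order $m$ used in~\cite{JSS} is
$$Lc(w)=\int_0^\infty c(\tau)e^{-w\tau^{1/m}}d\tau,\qquad w\in\C_+.$$
Putting $\tau=r^m$ and using Plancherel's theorem on vertical lines, we get the half-plane identity
\begin{equation}\label{eq.PW}
\int_{\C_+}|Lc(w)|^2(\Re w)^{m-2}dA(w)=2^{2-m}\pi m\,(m-2)!\int_0^\infty|c|^2d\tau.
\end{equation}
We first carry it to an arbitrary admissible polygon $\Omega$.

\begin{lemma}\label{lem.bounded}
Fix $l$, and let $b,\mu\colon\R\to\C$ be measurable, with $be^{h_l}$ and $\mu-\nu_l$ bounded. Then
$$L_{b,\mu}c=\int_\R c(\tau)b(\tau)e_{\mu(\tau)}\,d\tau$$
defines a bounded operator from $L^2(\R)$ into $\A(\Omega)$. If $(\widetilde b,\widetilde\mu)$ is another such pair, and both $(b-\widetilde b)e^{h_l}$ and $\mu-\widetilde\mu$ tend to $0$ at $\pm\infty$, then $L_{b,\mu}-L_{\widetilde b,\widetilde\mu}$ is compact.
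\end{lemma}
\begin{proof1}
For $\theta\in\Theta$, the isometry $w_\theta(z)=h(e^{i\theta})-e^{i\theta}(1-z)$ maps $\Omega$ into $\C_+$, and $\delta\le\Re w_\theta$. If $\theta=\arg\nu_l(\tau)$, then $e^{-h_l(\tau)}e_{\nu_l(\tau)}=\exp(-|\tau|^{1/m}w_\theta)$. So $L_l:=L_{e^{-h_l},\nu_l}$ is bounded, by~\eqref{eq.PW}. In general,
$$L_{b,\mu}c=\sum_{n\ge0}\frac{(1-z)^n}{n!}\,L_l\big(be^{h_l}(\mu-\nu_l)^nc\big),$$
and the series converges in operator norm. If $\eta$ is bounded and tends to $0$ at $\pm\infty$, then $c\mapsto L_l(\eta c)$ is compact: it is the norm limit of the Hilbert--Schmidt operators obtained by truncating $\eta$. We apply this to each term of the difference of the two series.
\end{proof1}

The transpose of $L_{b,\mu}$ sends a functional $\ell$ to the function $b(\tau)\ell(e_{\mu(\tau)})$.

The analogue of the next result for Hardy--Smirnov spaces is classical, see B.~Ya.~Levin and Yu.~I.~Lyubarskii~\cite{LL}. For $m=2$ it is a form of the separation of singularities in~\cite{HO}.

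\begin{theo}\label{th.polygon}
Let $\widetilde\nu_1,\dots,\widetilde\nu_m\colon\R\to\C$ be continuous, with $\widetilde\nu_l-\nu_l\to0$ at $\pm\infty$. Then
$$(c_l)\longmapsto\sum_{l=1}^m\int_\R c_l\,e^{-h_l}e_{\widetilde\nu_l}\,d\tau$$
maps $L^2(\R)^m$ onto $\A(\Omega)$. In particular, the $e_\mu$, $\mu\in\C$, span a dense subspace of $\A(\Omega)$.
\end{theo}
\begin{proof1}
(a) Suppose first that $\widetilde\nu_l=\nu_l$. We must write each $f\in\A(\Omega)$ as
\begin{equation}\label{eq.repr}
\sum_{\theta\in\Theta}\int_0^\infty\gamma_\theta(r)e^{-rw_\theta(z)}dr,\qquad\text{with}\quad\gamma_\theta\in L^2(r^{1-m}dr).
\end{equation}
We may move the origin to a point of $\Omega$ and add imaginary constants to the $w_\theta$. Thus $w_\theta(z)=b_\theta+e^{i\theta}z$ with $b_\theta>0$. Put $I(t)=\int_{\partial\Omega}|f(t\zeta)|^2|d\zeta|$. Since $\delta(t\zeta)\ge(1-t)\delta(0)$,
\begin{equation}\label{eq.I}
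\int_0^1I(t)(1-t)^{m-2}\,t\,dt\le C\|f\|^2.
\end{equation}
For $z\in\Omega$ and $0<t<1$ we have $f(t^2z)=\frac1{2\pi i}\int_{\partial\Omega}f(t\zeta)(\zeta-tz)^{-1}d\zeta$. On the side where $\Re w_\theta(\zeta)=0$,
$$
\frac1{\zeta-tz}=-\frac{e^{i\theta}}t\int_0^\infty e^{rw_\theta(\zeta)/t}\,e^{-rb_\theta(1-t)/t}\,e^{-rw_\theta(z)}dr.
$$
By Plancherel's theorem on each side we obtain
$$
f(t^2z)=\sum_\theta\int_0^\infty p_{\theta,t}(r)e^{-rb_\theta(1-t)/t}e^{-rw_\theta(z)}dr,\qquad\int_0^\infty|p_{\theta,t}|^2dr\le\frac{I(t)}t.
$$
Hence $F(z):=\int_0^1f(t^2z)(1-t^2)^{m-1}2t\,dt$ equals $\sum_\theta\int_0^\infty p_\theta(r)e^{-rw_\theta(z)}dr$, where, by the Cauchy--Schwarz inequality,
$$
|p_\theta(r)|^2\le C\int_0^1|p_{\theta,t}(r)|^2(1-t)^{m-2}t^2dt\ \int_0^1(1-t)^me^{-2rb_\theta(1-t)}dt.
$$
With~\eqref{eq.I} this gives $\int|p_\theta|^2(1+r)^{m+1}dr\le C\|f\|^2$.

Now $z^mF(z)=\int_0^z(z-\zeta)^{m-1}f(\zeta)d\zeta$, so $(m-1)!\,f=(z^mF)^{(m)}$. By Leibniz's rule,
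$$
f=\sum_\theta\sum_{j=0}^mz^jg_{\theta j},\qquad g_{\theta j}=\int_0^\infty\gamma_{\theta j}(r)e^{-rw_\theta}dr,\qquad\int_0^\infty|\gamma_{\theta j}|^2(1+r)^{1-m}dr\le C\|f\|^2.
$$
We have $\|g_{\theta j}\|\le C\|f\|$, using~\eqref{eq.PW} for $r>1$ and the boundedness of $\Omega$ for $r<1$.

It remains to remove the factors $z^j$. As $\eps\to0^+$, the functions
$$e^{-\eps w_\theta}\,e^{-ij\theta}\Big(\frac{1-e^{-\eps w_\theta}}{\eps}-b_\theta\Big)^j$$
tend to $z^j$ uniformly on $\Omega$. They are linear combinations of the $e^{-n\eps w_\theta}$ with $n\ge1$. Multiplication by $e^{-n\eps w_\theta}$ shifts $\gamma_{\theta j}$ to the right by $n\eps$, which produces an element of $L^2(r^{1-m}dr)$. So, for a small $\eps$ independent of $f$, we find a function of the form~\eqref{eq.repr} within distance $\|f\|/2$ of $f$, with $\|\gamma_\theta\|\le C\|f\|$. Iterating and summing, we represent $f$ itself.

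(b) In general the operator is almost onto, by (a) and Lemma~\ref{lem.bounded}. If a functional $\ell$ vanishes on its range, the entire function $\mu\mapsto\ell(e_\mu)$ vanishes on the curve $\widetilde\nu_1(\R)$, hence everywhere. Then $\ell=0$ by (a).
\end{proof1}

Although it will not be needed below, we record the resulting form of Borel's theorem. Let $Q_R=\{w:\Re(e^{i\theta}w)<R\text{ for all }\theta\in\Theta\}$, a regular $2m$-gon.

\begin{coro}
Let $R>0$. A sequence $(c_n)_{n\in\N_0}$ is the sequence of derivatives at $0$ of a function $v$ with $e^{R|\tau|^{1/m}}\widehat v\in L^2(\R)$ if and only if its Borel transform of order $m$, $\sum_nc_nw^{mn}/(mn)!$, is the Taylor series of an element of $\A(Q_R)$.
\end{coro}
\begin{proof1}
Apply Theorem~\ref{th.polygon} in the variable $w=1-z$, and average over the rotations by $m$-th roots of unity. The average of $e^{\nu w}$ is $E_m(\nu^mw^m)$, where $E_m(\zeta)=\sum_n\zeta^n/(mn)!$, and $\nu_l(\tau)^m=(-1)^{k+1}i\tau$. So the invariant elements of $\A(Q_R)$ are exactly the functions $\frac1{2\pi}\int\widehat v(\tau)E_m(i\tau w^m)d\tau$ with $v$ as stated. Their Taylor coefficients are $v^{(n)}(0)/(mn)!$.
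\end{proof1}

For $m=2$ a result of this kind is due to L.~Davron and P.~Lissy~\cite{DL}. The ratio $\cos(\pi/2m)$ between the two radii of $Q_R$ corresponds to the optimal loss of type found by B.~S.~Mityagin~\cite{Mi}.

We turn to the second half-plane statement. The Hardy projections are unbounded for weights like $\exp(\rho|\tau|^{1/m})$, but the Borel kernel shows that they are bounded on functions with vanishing moments. Commuting an entire function with a Cauchy integral is a device from the theory of weighted polynomial approximation, see~\cite[Ch.~VI]{Ko}. For $0\le j<m$ put
$$W_j(\la)=(1+\la)^{-j/m}\exp(\sigma\la^{1/m}),\qquad\sigma=\rho/\cos(\pi/2m).$$
We have $\sigma\Re\la^{1/m}\ge\rho|\la|^{1/m}$ on $\overline{\C_+}$, with equality on $i\R$.

\begin{lemma}\label{lem.split}
Suppose $W_jd\in L^2(i\R)$ and $\int\tau^nd(i\tau)d\tau=0$ for all $n\in\N_0$. Let $d=d^++d^-$ be the decomposition with $d^\pm\in H^2(\C_\pm)$. Then $W_j(\pm\la)d^\pm(\la)$ belongs to $H^2(\C_\pm)$, with norm at most $C\|W_jd\|_{L^2}$.
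\end{lemma}
\begin{proof1}
By the symmetry $\la\mapsto-\la$ it suffices to treat $d^+(\la)=\frac1{2\pi}\int d(i\tau)(\la-i\tau)^{-1}d\tau$. Consider the Mittag-Leffler function
$$
E(\la)=\sum_{n\ge0}\frac{(\sigma^m\la)^n}{(mn+j)!}=\frac1m\sum_{\zeta^m=1}(\zeta\sigma\la^{1/m})^{-j}\exp(\zeta\sigma\la^{1/m}).
$$
For $|\arg\la|\le3\pi/4$ the term $\zeta=1$ dominates at infinity, so $1+|E|\asymp|W_j|$ in this sector. Fix $\la\in\C_+$ and set
$$J(t)=\int_\R\frac{E(t\la)-E(ti\tau)}{\la-i\tau}\,d(i\tau)\,d\tau,\qquad0<t\le1.$$
If $\sigma t^{1/m}<\rho$, we may integrate the power series term by term, and the moment conditions give $J(t)=0$. For complex $t$ near a point of $(0,1)$ we have $|E(ti\tau)|\le C\exp(\rho'|\tau|^{1/m})$ with $\rho'<\rho$. So $J$ is analytic on $(0,1)$, and vanishes there. For $1/2\le t\le1$ we have $|E(ti\tau)|\le C|W_j(i\tau)|$, so $J(1)=0$ by dominated convergence.

This says that $Ed^+=(Ed)^+$. Thus both $d^+$ and $Ed^+$ have $H^2$ norm at most $C\|W_jd\|_{L^2}$, and so does $W_jd^+$.
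\end{proof1}

\section{Reachability results for linear equations}

We now take $\Omega=\Pi$. By~\eqref{eq.h}, \eqref{eq.roots}, \eqref{eq.phi} and Lemma~\ref{lem.bounded}, the operator
$$\Psi v=\sum_{l\le k}\int_\R v_l(\tau)\varphi_l(i\tau)\,d\tau$$
is bounded from $L^2(\R)^k$ into $\A(\Pi)$. Its range lies in $X$, because every $\mathcal S_\la$ does. By~\eqref{eq.K}, the input map $\Phi$ is then bounded from $L^2(\R;\C^k)$ into $X$. This justifies the definition of the reachable space, and shows that
$$\mathcal R_T(U)=\Phi\big(L^2(-T,0;U)\big)\subseteq X.$$

\begin{prop}\label{prop.onto}
The range of $\Psi$ is $X$.
\end{prop}
\begin{proof1}
(a) Let $f\in X$. By Theorem~\ref{th.polygon},
\begin{equation}\label{eq.Y}
f=\int_\R Y(i\tau)\,d\tau,\qquad Y(i\tau)=\sum_{l=1}^mc_l(\tau)e_{\mu_l(i\tau)},\qquad\|c_le^{h_l}\|_{L^2}\le C\|f\|,
\end{equation}
where the $c_l$ may be chosen linear in $f$. For $j<q$ put $d_j(i\tau)=Y(i\tau)^{(j)}(1)$. By~\eqref{eq.h}, $\|W_jd_j\|_{L^2}\le C\|f\|$. Moreover,
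$$\int_\R(i\tau)^nd_j(i\tau)\,d\tau=(P^nf)^{(j)}(1)=0,\qquad n\in\N_0.$$
So Lemma~\ref{lem.split} applies to $d_j=d_j^++d_j^-$.

(b) We remove these boundary values. For $\la\in\overline{\C_+}$ and $j<q$, let $\eta_j^+(\la)$ be the combination of $e_{\mu_{k+1}},\dots,e_{\mu_m}$ whose derivative of order $n$ at $1$ is $\delta_{nj}$ for $n<q$. Its coefficients are $O((1+|\la|)^{-j/m})$.

Fix a large $R$, and continue $\mu_{k+1},\dots,\mu_m$ from the upper imaginary axis to $\{\Re\la\le0,\ |\la|\ge R\}$. They keep the form~\eqref{eq.roots}, now with $\pi/2\le\arg\la\le3\pi/2$. Define $\eta_j^-$ on this set in the same way, and put $\eta_j^-=\eta_j^+$ on the segment $(-iR,iR)$. At $\la=i\tau$ with $\tau\le-R$, the continued roots are $\mu_{k+2},\dots,\mu_m,\mu_1$, and $\arg\nu_1(\tau)=-\theta_0$. Hence every $e_{\mu_l}$ occurring in $\eta_j^\pm(i\tau)$ has $h_l(\tau)=\rho|\tau|^{1/m}$. It follows that, on $i\R$,
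$$
Y-\sum_{j<q}\big(d_j^+\eta_j^++d_j^-\eta_j^-\big)=\sum_{l=1}^mc_l'e_{\mu_l},\qquad\|c_l'e^{h_l}\|_{L^2}\le C\|f\|.
$$
This function vanishes to order $q$ at $1$, so it equals $\sum_{l\le k}v_l\varphi_l$ with $v_l=c_l'e^{\mu_l}\in L^2(\R)$. We obtain
$$f=\Psi v+g,\qquad g=\sum_{j<q}\int_\R\big(d_j^+\eta_j^++d_j^-\eta_j^-\big)(i\tau)\,d\tau\in X.$$

(c) Let $|z-1|<\rho$. Where it is defined, $\eta_j^\pm(\la)(z)/W_j(\pm\la)$ is $O\big(\exp(-(\rho-|z-1|)|\la|^{1/m})\big)$. Also $W_j(\pm\la)d_j^\pm$ is a Hardy function, and Hardy functions are $O(|\Re\la|^{-1/2})$. By Cauchy's theorem, the integral of $d_j^+\eta_j^+$ is zero, and the integral of $d_j^-\eta_j^-$ over $|\tau|\ge R$ can be moved to the left half of the circle $|\la|=R$. Only bounded paths remain. So $g$ extends to an entire function with
$$|g(z)|\le C\|f\|e^{C|z|}.$$
In particular $f\mapsto g$ is compact on $X$, and $\Psi$ is almost onto.

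(d) Let $\ell\in X'$ vanish on the range of $\Psi$. It vanishes on $\mathcal S_\la$ for $\la\in i\R$, so the entire functions $\ell(\psi_j(\la))$ are identically zero. Since $g$ has exponential type, the numbers $g_{nj}=(P^ng)^{(j)}(1)$, $j<m$, are $O(M^n)$ for some $M$. Then
$$g=\frac1{2\pi i}\oint_{|\la|=2M}\ \sum_{j=q}^{m-1}\Big(\sum_{n\ge0}g_{nj}\la^{-n-1}\Big)\psi_j(\la)\,d\la,$$
because the functionals $(P^n\,\cdot\,)^{(j)}(1)$, $j<m$, agree on both sides. Hence $\ell(f)=\ell(g)=0$ for every $f\in X$, and the closed range of $\Psi$ is all of $X$.
\end{proof1}

The operator $\Psi$ has $k$ scalar inputs defined on the whole line. We next show that one input, acting for a short time, loses only finitely many dimensions. The use of the Mellin transform to compare the rays of a sector goes back to M.~M.~Dzhrbashyan~\cite{Dz}.

\begin{prop}\label{prop.one}
For every $T>0$, the operator $\Phi\colon L^2(-T,0;\C u_*)\to X$ is almost onto.
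\end{prop}
\begin{proof1}
(a) We first prove this with $\R$ in place of $(-T,0)$. If $k=1$, it follows from Proposition~\ref{prop.onto}, \eqref{eq.K} and Lemma~\ref{lem.bounded}. Let $k\ge2$ and $\ell\in X'$, extended by zero on $X^\perp$. The functions below depend linearly on $\ell$. We write $A\equiv B$ when $\ell\mapsto A-B$ is compact, into $L^2(r^{m-1}dr)$ for functions of $r>0$ and into $L^2(\R)$ for functions of $\xi\in\R$.

For $l\le k$ and $\theta=\alpha_l\pm\pi/(2m)$, put $G_\theta(r)=\ell(\varphi_l(\pm ir^m))$. By Proposition~\ref{prop.onto},
\begin{equation}\label{eq.lower}
\|\ell\|\le C\sum_{\theta\in\Theta,\ |\theta|\le\theta_0}\|G_\theta\|.
\end{equation}
Consider the entire functions of exponential type
$$F(\mu)=e^{-\mu}\ell(e_\mu),\qquad F_l(\mu)=e^{-\mu}\sum_{n>k}\kappa_{nl}\,\ell(e_{\mu\omega_n/\omega_l}).$$
By Lemma~\ref{lem.bounded} and~\eqref{eq.h}, for $\theta=\alpha_l\pm\pi/(2m)$ both $F(re^{i\theta})$ and $F_l(re^{i\theta})$ have norm at most $C\|\ell\|$, and
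\begin{equation}\label{eq.G}
G_\theta(r)\equiv F(re^{i\theta})-F_l(re^{i\theta}),\qquad\text{with}\quad F_l(re^{i\theta})\equiv0\ \text{ if }|\theta|<\theta_0.
\end{equation}
The function $F$ is bounded for $|\arg\mu|\le\theta_0$. The function $F_l$ is bounded on its two rays, hence between them by the Phragm\'en--Lindel\"of principle.

Put $s=m/2+i\xi$. The Mellin transform $\mathcal MG(\xi)=\int_0^\infty G(r)r^{s-1}dr$ is an isomorphism from $L^2(r^{m-1}dr)$ onto $L^2(\R)$. For $B=F$ or $B=F_l$ there is a function $\widetilde B$ such that
$$\mathcal M[B(re^{i\theta})]=e^{-i\theta s}\widetilde B(\xi)$$
for all the rays just considered for $B$. Indeed, one applies Cauchy's theorem to $B(\mu)e^{-\eps\mu}\mu^{s-1}$ and lets $\eps\to0^+$. Note that $|e^{-i\theta s}|=e^{\theta\xi}$.

By~\eqref{eq.G}, $e^{(\theta_0-\pi/m)\xi}\widetilde F_k\equiv0$. Multiplying by bounded functions, we get $1_{\xi<0}\,e^{\theta_0\xi}\widetilde F_k\equiv0$, and $1_{\xi>0}\,e^{\theta\xi}\widetilde F_k\equiv0$ for $\theta\le\theta_0-\pi/m$. The symmetric statements hold for $\widetilde F_1$. Therefore the single function
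$$Z=\widetilde F-1_{\xi>0}\widetilde F_k-1_{\xi<0}\widetilde F_1$$
satisfies
\begin{equation}\label{eq.Z}
\mathcal MG_\theta\equiv e^{-i\theta s}Z\qquad\text{for all }\theta\in\Theta,\ |\theta|\le\theta_0.
\end{equation}

Up to isomorphisms, the transpose of $\Phi$ sends $\ell$ to the pair $G^\pm(r)=\ell(K(\pm ir^m)u_*)$. By~\eqref{eq.K}, Lemma~\ref{lem.bounded} and~\eqref{eq.Z},
$$\mathcal MG^\pm\equiv e^{\mp i\pi s/(2m)}A(s)Z,\qquad A(s)=\sum_{l\le k}a_le^{-i\alpha_ls}=e^{-i\alpha_1s}\,p(e^{-2\pi is/m}),$$
where $p(\zeta)=\sum_{l\le k}a_l\zeta^{l-1}$. By~\eqref{eq.K}, $A(-j)=\delta_{j0}$ for $0\le j<k$. So $p$ has degree $k-1$, and its zeros are $e^{2\pi ij/m}$, $1\le j<k$. None of them is real, whereas $e^{-2\pi is/m}=-e^{2\pi\xi/m}$. It follows that $|A(s)|\asymp e^{\pi(k-1)|\xi|/m}$, and so
$$\max_\pm\big|e^{\mp i\pi s/(2m)}A(s)\big|\asymp e^{\theta_0|\xi|}\ge|e^{-i\theta s}|,\qquad|\theta|\le\theta_0.$$
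Together with~\eqref{eq.lower} and~\eqref{eq.Z}, this gives $\|\ell\|\le C(\|G^+\|+\|G^-\|)+\|Q\ell\|$ with $Q$ compact, as required.

(b) By~\eqref{eq.input}, $\Phi$ vanishes on $L^2(0,\infty)$, so it remains to show that it is compact on $L^2(-\infty,-T)$. For $u\in C_c^\infty(-\infty,0)$, a shift of the line of integration gives
$$\Phi\big((1-e^t)u\big)=\frac1{2\pi}\int_\R\big(K(i\tau)-K(1+i\tau)\big)\widehat u(\tau)\,d\tau.$$
Both $\mu_l(i\tau)$ and $\mu_l(1+i\tau)$ equal $\nu_l(\tau)+o(1)$. By~\eqref{eq.phi}, \eqref{eq.K} and Lemma~\ref{lem.bounded}, the right-hand side is a compact operator of $u$. Since $(1-e^t)^{-1}$ is bounded on $(-\infty,-T)$, we are done.
\end{proof1}

We come to the main theorem. The last part of its proof is a compactness--uniqueness argument of the kind used for KdV by L.~Rosier~\cite{Ro97}.

\begin{theo}\label{th.main}
Let $P$ be a polynomial of degree $m\ge2$ with leading term $(-1)^{q+1}\xi^m$, let the subspace $U\subseteq\C^k$ contain a vector with first coordinate $1$, and let $T>0$.
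\begin{itemize}
\item[(i)] $\mathcal R_T(U)$ is a closed subspace of finite codimension in $X$, and does not depend on $T$. The least $L^2$ norm of a control producing $f\in\mathcal R_T(U)$ is comparable to $\|f\|_{\A(\Pi)}$.
\item[(ii)] $\mathcal R_T(U)=X$ if and only if
\begin{equation}\label{eq.F}
U+\beta\mathcal S_\la=\C^k\qquad\text{for every }\la\in\C.\tag{F}
\end{equation}
In particular, $\mathcal R_T(U)=X$ when $U=\C^k$, and so always when $m\le3$.
\end{itemize}
\end{theo}
\begin{proof1}
(i) Proposition~\ref{prop.one} and the open mapping theorem give everything except the independence of $T$. For this we show that the annihilator of $\mathcal R_T(U)$ in $X'$ is
$$N=\{\ell\in X':\ \ell(K(\la)u)=0\ \text{ for all }\la\in\overline{\C_+},\ u\in U\}.$$
Clearly $N$ annihilates $\mathcal R_T(U)$. Conversely, let $\ell$ annihilate it, fix $u\in U$ and put $G(\la)=\ell(K(\la)u)$. Then $G\in L^2(i\R)$, and by~\eqref{eq.input} we have $\int G(i\tau)\widehat v(\tau)d\tau=0$ for all $v\in L^2(-T,\infty)$. So $G(i\tau)$ is the Fourier transform of a function supported in $[T,\infty)$. By boundary uniqueness, $e^{T\la}G\in H^2(\C_+)$.

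Let $D(\la)=\det(\beta\psi_q(\la),\dots,\beta\psi_{m-1}(\la))$, which has no zeros in $\overline{\C_+}$. By Cramer's rule, $DG$ extends to an entire function of order at most $1/m<1$. It decays exponentially on the positive axis, so it vanishes identically. Thus $\ell\in N$.

(ii) Suppose that~\eqref{eq.F} fails, so that a nonzero linear form $b$ on $\C^k$ vanishes on $U+\beta\mathcal S_{\la_*}$. For $f\in X$ put $\ell(f)=b(\beta g)$, where $g$ is any solution of $(P-\la_*)g=f$ vanishing to order $q$ at $1$. This does not depend on the choice of $g$, and $\ell\in X'$ by Lemma~\ref{lem.ode}. For $\la\ne\la_*$ and $u\in\C^k$ we have $\ell(K(\la)u)=b(u)/(\la-\la_*)$. So $\ell$ is a nonzero element of $N$.

Conversely, suppose $N\ne0$. For $f\in X$, let $\mathsf Rf$ be the unique solution $g$ of $Pg=f$ which vanishes to order $q$ at $1$ and has $\beta g=0$. By Lemma~\ref{lem.ode} and the existence of $K(0)$, $\mathsf R$ is a bounded operator on $X$, and
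$$\la\,\mathsf RK(\la)=K(\la)-K(0).$$
Hence $\ell\mapsto\ell\circ\mathsf R$ maps the finite dimensional space $N$ into itself. Take an eigenvector $\ell\in N$, with eigenvalue $\zeta$. The linear form $b=\ell\circ K(0)$ vanishes on $U$, and
$$(1-\zeta\la)\,\ell\circ K(\la)=b,\qquad\la\in\overline{\C_+}.$$
We have $b\ne0$, for otherwise $\ell$ would vanish on the range of $\Psi$, which is $X$. Also $\zeta\neq0$, because $\ell\circ K$ is square integrable on $i\R$. Evaluating at $\beta\psi_j(\la)$ we get
$$(1-\zeta\la)\,\ell(\psi_j(\la))=b(\beta\psi_j(\la)),\qquad q\le j<m.$$
Both sides are entire. Taking $\la=1/\zeta$, we see that $b$ vanishes on $\beta\mathcal S_{1/\zeta}$, so~\eqref{eq.F} fails.
\end{proof1}

For $m=3$ this is the statement on~\eqref{eq.kdv} given in the introduction. If $a=0$, the compatibility conditions reduce to the symmetry $f(1+e^{2\pi i/3}w)=e^{4\pi i/3}f(1+w)$. The hexagon is inscribed in the circle $|z-1|=1$, so with $L^2$ controls the radius in~\cite{MRRR} may be replaced by $1$, whatever $a$ is.

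Condition~\eqref{eq.F} is the form taken here by Fattorini's test~\cite{Fa}. As an example, it holds for $y_t+y_{xxxx}=0$ with the single control $y(t,0)=u(t)$, $y_x(t,0)=0$. Indeed, its failure at $\la=-\gamma^4\ne0$ would mean $\cosh\gamma=\cos\gamma$ and $\sinh\gamma=-\sin\gamma$. These imply $\sin\gamma=\sinh\gamma=0$, which is impossible. For $\la=0$ one uses $(1-x)^2\in\mathcal S_0$.

For parabolic equations we also obtain the direct extension of the theorem in~\cite{HO}, which is the case $m=2$ below.

\begin{theo}\label{th.two}
Let $m=2k$, and let all the data $\partial_x^jy(t,0)$, $\partial_x^jy(t,1)$, $0\le j<k$, be controls in $L^2(0,T)$. Then the reachable space of $\partial_ty=Py$ is $\A(\Diamond)$, where $\Diamond$ is the rhombus
$$\Diamond=\Big\{z:\ |\arg z|<\frac\pi{2m},\ |\arg(1-z)|<\frac\pi{2m}\Big\}.$$
\end{theo}
\begin{proof1}
The rhombus is admissible and contained in $\Pi$. For it, $h_l=\Re\nu_l$ if $l\le k$ and $h_l=0$ if $l>k$. Let $\Psi^*$ be the counterpart of $\Psi$ for controls at $1$, obtained by the reflection $x\mapsto1-x$; we take $\la_0$ large enough for both ends. By linearity, Theorem~\ref{th.main} and Proposition~\ref{prop.onto}, the reachable space is the sum of the ranges of $\Psi$ and $\Psi^*$, which lie in $\A(\Diamond)$.

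As operators into $\A(\Diamond)$, the terms with $n>k$ in~\eqref{eq.phi} are compact, by Lemma~\ref{lem.bounded}. So, up to compact operators, $\Psi$ has the kernels $e^{-\mu_l}e_{\mu_l}$, $l\le k$, and by reflection $\Psi^*$ has the kernels $e_{\mu_l}$, $l>k$. By Theorem~\ref{th.polygon}, the sum of the ranges is closed.

A functional annihilating this sum vanishes, for $\la\in i\R$, on the solutions of $Pg=\la g$ with a zero of order $k$ at $1$, and on those with a zero of order $k$ at $0$. These two $k$-dimensional spaces meet only in $0$, as $\beta$ is injective on $\mathcal S_\la$. So the functional vanishes on $e_{\mu_1(\la)}$ for $\la\in i\R$. It then vanishes on every $e_\mu$, and is zero.
\end{proof1}

\section{The nonlinear Korteweg--de Vries equation}

Let $m=3$, so that $\Pi$ is the regular hexagon, and let $a\in\R$. We consider
\begin{equation}\label{eq.nl}
y_t+y_{xxx}+ay_x+yy_x=0,\quad y(t,0)=u(t),\quad y(t,1)=y_x(t,1)=0,\quad y(0,\cdot)=0.
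\end{equation}
Controls are now real functions $u\in H^1(0,T)$ with $u(0)=0$. Solutions are real functions in $H^1(0,T;L^2(0,1))\cap L^2(0,T;H^3(0,1))$, and they are unique by the energy estimate. The matching state space is
$$\A^3=\{f\in\A(\Pi):\ f'''\in\A(\Pi)\},\qquad\|f\|_{\A^3}^2=\|f\|^2+\|f'''\|^2.$$
For smooth solutions the equation gives $\partial_t^ny=J_n(y)$, where $J_n(f)$ is $(-1)^nf^{(3n)}$ plus a polynomial in derivatives of lower order. As in~\cite{LRR}, this leads to the compatibility set
$$\mathcal C=\{f\in\A^3:\ f\text{ is real on }(0,1),\ \ J_n(f)(1)=J_n(f)'(1)=0\ \text{ for all }n\in\N_0\}.$$
Like~\cite{LRR}, we solve the equation in the $x$ direction in spaces of Gevrey functions of time. Here the type of these spaces is exactly the distance to $\partial\Pi$.

\begin{theo}\label{th.nonlinear}
For every $T>0$ there exist $\eps,C>0$ with the following properties.
\begin{itemize}
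\item[(i)] If $\|u\|_{H^1}\le\eps$, then~\eqref{eq.nl} has a solution, $y(T,\cdot)\in\mathcal C$, and $\|y(T,\cdot)\|_{\A^3}\le C\|u\|_{H^1}$.
\item[(ii)] If $f\in\mathcal C$ and $\|f\|_{\A^3}\le\eps$, then $f=y(T,\cdot)$ for a control with $\|u\|_{H^1}\le C\|f\|_{\A^3}$.
\end{itemize}
\end{theo}
\begin{proof1}
We shift the time interval to $(-T,0)$ and put $y=e^{\la_0t}Y$, with $\la_0$ as in Subsection~\ref{sub.system}. Let $\chi$ be a real, compactly supported Gevrey function of order $2$, equal to $e^{\la_0t}$ near $[-T,0]$. It suffices to study
$$Y_t=PY-\chi YY_x,\qquad P=-\partial_x^3-a\partial_x-\la_0,$$
with controls in $\mathcal U=H_0^1(-T,\infty)$. Functions of time are extended by zero to $t<-T$. By Lemma~\ref{lem.ode}, $\A^3=\{f:Pf\in\A(\Pi)\}$, with the equivalent norm $\|f\|+\|Pf\|$.

We will use the following fact on supports. Let $v\in L^2(-T,\infty)$, and let $B$ be holomorphic and $O(\exp(C|\la|^{1/3}))$ on $\overline{\C_+}$. If $B(i\tau)\widehat v(\tau)\in L^2$, then it is the Fourier transform of an element of $L^2(-T,\infty)$. This is Smirnov's maximum principle, since $B$ is the quotient of a bounded function by an outer function $\exp(-C'\la^{1/3})$.

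(a) \emph{$\Phi$ maps $\mathcal U$ boundedly onto $X\cap\A^3$.} Boundedness follows from $P\Phi u=\Phi u'$. If $f\in X\cap\A^3$, Theorem~\ref{th.main} gives $Pf=\Phi v$ with $v\in L^2(-T,0)$. Choose $u\in\mathcal U$ with $u'=v$ on $(-T,0)$. Then $f-\Phi u\in\mathcal S_0=\C\psi_2(0)$, and it remains to reach $\psi_2(0)$.

Take a Gevrey function $\vartheta$ of order $2$, compactly supported in $(-T,\infty)$ and equal to $1$ near $0$. Define $u_1\in\mathcal U$ by $\widehat u_1(\tau)=\widehat\vartheta(\tau)\,\beta\psi_2(i\tau)$. Then $\Phi u_1=\frac1{2\pi}\int\widehat\vartheta(\tau)\psi_2(i\tau)d\tau$ lies in $X$ and satisfies $(P^n\Phi u_1)''(1)=\vartheta^{(n)}(0)=\delta_{n0}$. Hence $\Phi u_1=\psi_2(0)$.

(b) \emph{A projection which is injective on $\mathcal C$.} For $m=3$ all the $h_l$ equal $\rho|\tau|^{1/3}$. Also $\psi_2(i\tau)$ is a combination of the $e_{\mu_l}$ with coefficients $O((1+|\tau|)^{-2/3})$. Write any $f\in\A(\Pi)$ as in~\eqref{eq.Y}, and put
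$$\mathsf Pf=\int_\R\Big(\sum_{l=1}^3c_l(\tau)\mu_l(i\tau)^2\Big)\psi_2(i\tau)\,d\tau.$$
By Lemma~\ref{lem.bounded}, $\mathsf Pf\in X$ and $\|\mathsf Pf\|\le C\|f\|$. It is the only element of $X$ with $(P^n\mathsf Pf)''(1)=(P^nf)''(1)$ for all $n$. So $\mathsf P$ is a bounded projection onto $X$ which preserves real functions. It commutes with $P$ on $\A^3$, and therefore projects $\A^3$ boundedly onto $X\cap\A^3$.

The numbers $J_n(f)(1)$, $J_n(f)'(1)$ and $(P^nf)''(1)$ determine recursively the derivatives of $f$ at $1$ of orders $3n$, $3n+1$ and $3n+2$. Hence $\mathsf P$ is injective on $\mathcal C$.

(c) \emph{Construction of the solution.} Put $\mathsf n(w)=\max_{\theta\in\Theta}\Re(e^{i\theta}w)$. This is a norm on $\R^2$, and $\delta(z)=\rho-\mathsf n(z-1)$ on $\overline\Pi$. For $z\in\overline\Pi$, $|w|\le1$ and $0\le j\le3$, the expansions in the $e_{\mu_l}$ give
\begin{equation}\label{eq.kernels}
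\begin{aligned}
|K(i\tau)^{(j)}(z)|&\le C(1+|\tau|)^{j/3}e^{-\delta(z)|\tau|^{1/3}},\\
|\psi_2(i\tau)^{(j)}(1+w)|&\le C(1+|\tau|)^{(j-2)/3}e^{\mathsf n(w)|\tau|^{1/3}}.
\end{aligned}
\end{equation}
For $s\ge0$, let $\mathcal E^s$ be the Banach space of holomorphic maps $Y\colon\Pi\to L^2(-T,\infty)$ with
$$\sup_{z\in\Pi}\big\|(1+|\tau|)^{s/3}e^{\delta(z)|\tau|^{1/3}}\widehat{Y(z)}\big\|_{L^2(\R)}<\infty.$$
For $s=3,4$, let $\mathcal F^s=\{Y:\partial_z^jY\in\mathcal E^{s-j},\ 0\le j\le3\}$. We need three operators.
\begin{itemize}
\item[(c.1)] Define $\mathsf Ku$ by $\widehat{\mathsf Ku(z)}=K(i\tau)(z)\widehat u$. By~\eqref{eq.kernels} and the fact on supports, $\mathsf K$ maps the elements of $H^{s/3}(\R)$ supported in $[-T,\infty)$ boundedly into $\mathcal F^s$.
\item[(c.2)] For $S\in\mathcal E^2$ define
$$\widehat{\mathsf VS(z)}(\tau)=\int_1^z\psi_2(i\tau)(1+z-\zeta)\,\widehat{S(\zeta)}(\tau)\,d\zeta.$$
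It solves $(\partial_t-P)\mathsf VS=S$ with zero Cauchy data at $1$. On the segment $[1,z]$ we have $\mathsf n(z-\zeta)=\delta(\zeta)-\delta(z)$. So~\eqref{eq.kernels} and the fact on supports show that $\mathsf V\colon\mathcal E^2\to\mathcal F^4$ is bounded, and that the value $\mathsf VS(0)$ at the vertex lies in $H^{4/3}(\R)$, with norm at most $C\|S\|$. Hence $\mathsf GS=\mathsf VS-\mathsf K(\mathsf VS(0))$ defines a bounded operator $\mathcal E^2\to\mathcal F^4$. It solves the same equation with the three homogeneous boundary conditions.
\item[(c.3)] The bilinear map $\mathsf B(Y_1,Y_2)=-\chi Y_1\partial_zY_2$ is bounded from $\mathcal F^3\times\mathcal F^3$ into $\mathcal E^2$. This follows from the subadditivity of $|\tau|^{1/3}$ and the product rule $H^1\cdot H^{2/3}\subset H^{2/3}$.
\end{itemize}
By the implicit function theorem, for small $u\in\mathcal U$ the equation
$$Y=\mathsf Ku+\mathsf G\mathsf B(Y,Y)$$
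has a unique small solution $Y\in\mathcal F^3$, which depends smoothly on $u$. For real $u$ it is real on $(0,1)$, by uniqueness, and it yields the solution of~\eqref{eq.nl}.

(d) \emph{The final state.} For $Z\in\mathcal F^4$ and $j\le3$, the Cauchy--Schwarz inequality gives
$$\big|\partial_z^jZ(z)|_{t=0}\big|^2\le C\|Z\|^2\int_\R|\tau|^{-2/3}e^{-2\delta(z)|\tau|^{1/3}}d\tau=\frac{3C\|Z\|^2}{\delta(z)}.$$
So evaluation at $t=0$ is bounded from $\mathcal F^4$ into $\A^3$. With (a), this shows that the final state
$$\Xi(u)=\Phi u+\mathsf G\mathsf B(Y,Y)|_{t=0}$$
is a smooth $\A^3$-valued function of $u$ near $0$, with $\Xi(0)=0$ and differential $\Phi$ at $0$. The function $Y$ is smooth on $\R\times\Pi$. Differentiating the boundary conditions at $1$ with respect to $t$, we get $\Xi(u)\in\mathcal C$ for real $u$. This proves (i).

By (a) and (b), the differential of $\mathsf P\circ\Xi$ at $0$ maps the real elements of $\mathcal U$ onto those of $X\cap\A^3$. We apply the inverse function theorem on the orthogonal complement of its kernel. For every small $f\in\mathcal C$ it gives a real $u$ with $\|u\|\le C\|f\|_{\A^3}$ and $\mathsf P\Xi(u)=\mathsf Pf$. Since $\mathsf P$ is injective on $\mathcal C$, we conclude that $\Xi(u)=f$. This proves (ii).
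\end{proof1}

No value of $a$ is excluded in Theorem~\ref{th.nonlinear}. After rescaling, this means that the critical lengths, which govern the control of KdV from the right endpoint~\cite{Ro97}, play no role in the description of the states reached from the left.

\end{document}
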